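\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Interval exchange transformations at prime times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for almost every interval exchange transformation with irreducible
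combinatorics, every orbit equidistributes along the primes, with a power saving.
The same is true for the time-one map of the vertical flow on almost every
translation surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By theorems of Bourgain \cite{Bo1} and Wierdl \cite{Wi}, if $T$ preserves a
probability measure and $f\in L^r$ with $r>1$, then the averages
\begin{equation}\label{eq:pnt}
\frac1{\pi(N)}\sum_{p\leq N}f(T^px)
\end{equation}
converge for almost every $x$. Here $p$ runs over the primes and $\pi(N)$ counts
those up to $N$. These theorems say nothing about a given orbit. As a step beyond
his M\"obius orthogonality conjecture \cite{Sa}, Sarnak asked which systems satisfy
a \emph{prime number theorem} (PNT), meaning that \eqref{eq:pnt} converges for
\emph{every} $x$ and every continuous $f$. Few such systems are known. They include
rotations, by the work of Vinogradov, nilsystems \cite{GT}, automatic systems
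\cite{MR,Mu} and uniquely ergodic analytic skew products over rotations
\cite{KLR1}. For horocycle flows there are partial results in \cite{SU,FKR}.

M\"obius orthogonality is known much more widely, because it follows from
qualitative disjointness of powers \cite{BSZ}. The primes have density $1/\log N$,
so an application of the Cauchy--Schwarz inequality which forgets the primality
condition loses a power of $\log N$, and qualitative information is then useless.
Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} recover this loss from disjointness
with a \emph{polynomial rate}, which for horocycle flows is provided by
Lindenstrauss, Mohammadi and Wang \cite{LMW}. The second variable of their bilinear
sums is a small prime factor, and so their theorem concerns products of two primes.

In this paper we prove a polynomial rate for interval exchange transformations (IETs).
We average over the length parameter rather than a small prime, and for this reason
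we reach the primes themselves. Let $\cA$ be an alphabet of $d\geq2$ letters and let
$\sigma$ be a pair of orderings of $\cA$. We always assume that $\sigma$ is
\emph{irreducible}: for $0<j<d$ the first $j$ letters of the two orderings form
different sets. Given $\lambda\in\R_+^{\cA}$, cut $[0,\sum\lambda_\alpha)$ into
intervals $I_\alpha$ of lengths $\lambda_\alpha$, closed on the left and open on the
right, following the first ordering. The IET $T_{\sigma,\lambda}$ rearranges them by
translations according to the second.

Almost every IET is uniquely ergodic \cite{Ma,Ve1}, rigid \cite{Ve2} and, unless
$\sigma$ is of rotation type, weakly mixing \cite{AF}. Chaika \cite{Ch} proved that
any given ergodic transformation is disjoint from almost every IET. M\"obius
orthogonality holds for almost every exchange of three intervals \cite{CE}, and
in fact for almost every IET \cite{KLR2}. At prime times much less is known.
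Bourgain \cite{Bo2} obtained a PNT for a family of exchanges of three intervals,
and Ferenczi and Mauduit \cite{FM} gave examples with more intervals. These
families have measure zero. Apart from rotations, we know of no earlier PNT for
a set of IETs of positive measure. Our main result gives one for a set of full
measure.

\begin{theorem}\label{th:iet}
For every $d\geq2$ there is $\kappa>0$ with the following property. Let $\sigma$ be
irreducible and let $(a_n)$ be a bounded sequence of complex numbers. Then for
Lebesgue almost every $\lambda$ with $\sum\lambda_\alpha=1$, the map
$T=T_{\sigma,\lambda}$ satisfies
\begin{equation}\label{eq:main}
\sup_{x\in[0,1)}\ \sup_{J}\ \Big|\sum_{n\leq N}a_n\big(1_J(T^nx)-|J|\big)\Big|
\ll N^{1-\kappa},
\end{equation}
where $J$ runs over the subintervals of $[0,1)$. In particular almost every IET
satisfies a PNT: for every $x\in[0,1)$ and every $f\in C([0,1])$,
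\[
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\leq N}f(T^px)=\int_0^1f(y)\,dy .
\]
For $f$ of bounded variation the error is
$O(\operatorname{Var}(f)N^{-\kappa}\log N)$, uniformly in $x$.
\end{theorem}

Our second theorem concerns flows. For $h\in\R_+^{\cA}$ put
$\Delta_h=\{\lambda\in\R_+^{\cA}:\langle\lambda,h\rangle=1\}$. For
$\lambda\in\Delta_h$, let $(\phi_t)$ be the special flow over $T_{\sigma,\lambda}$
whose roof equals $h_\alpha$ on $I_\alpha$. It acts on
$X=\bigcup_\alpha I_\alpha\times[0,h_\alpha)$ and preserves the area $\mu$, which is
a probability measure. By a \emph{rectangle} we mean a product of two intervals
contained in one of the sets $I_\alpha\times[0,h_\alpha)$.

\begin{theorem}\label{th:flow}
Let $\sigma$, $(a_n)$ and $\kappa$ be as above and let $h\in\R_+^{\cA}$. Then for
almost every $(\lambda,\tau)\in\Delta_h\times\R_+$,
\[
\sup_{z\in X}\ \sup_{R}\ \Big|\sum_{n\leq N}a_n\big(1_R(\phi_{\tau n}z)-\mu(R)\big)\Big|
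\ll N^{1-\kappa},
\]
where $R$ runs over the rectangles. Moreover, in every stratum, for Masur--Veech
almost every translation surface of area one, the time-one map of the vertical
flow equidistributes along the primes at every point whose forward orbit avoids
the singularities.
\end{theorem}

The primes may be replaced by any fixed set having at least $N^{1-\kappa/2}$
elements up to $N$ for large $N$, such as the sums of two squares, or the numbers
$\lfloor p^c\rfloor$ with $c>1$ close to $1$. We also obtain a polynomial rate in
Chaika's theorem for pairs of IETs, uniformly in both points.

\begin{corollary}\label{cor:join}
Let $S$ be any IET of $[0,1)$ and let $J'=[y_1,y_2)\subset[0,1)$. For almost every
$T$ as in Theorem \ref{th:iet},
\[
\sup_{x,y,J}\Big|\sum_{0\leq n\leq N}\big(1_J(T^nx)-|J|\big)1_{J'}(S^ny)\Big|
\ll N^{1-\kappa}.
\]
\end{corollary}

The implied constants in these statements depend on the systems and on the weights.
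The exceptional null set has to depend on $(a_n)$, as one sees from
$a_n=1_J(T^nx)$. Our method gives no explicit IET, and $\kappa$ is too small to
reach sequences as sparse as the squares.

\subsection{Outline of the proof and new ideas}
Choose for each $\lambda$ the worst orbit $u_\lambda(n)=f(T_\lambda^nx_\lambda)$.
We want a power saving in $\int\beta_\lambda\sum_na_nu_\lambda(n)\,d\lambda$ for
arbitrary bounded $\beta_\lambda$. This is a type II sum in the variables $\lambda$
and $n$. As in \cite[Proposition 2.1]{FKR}, we use Cauchy--Schwarz to discard all
arithmetic information on the weights. The work lies in finding a polynomial rate
for IETs, where no analogue of \cite{LMW} is available.

In \cite{FKR}, closeness to a periodic orbit is the obstruction to such a rate.
For us it is the source of the rate. At a positive proportion of the scales of
Rauzy--Veech induction, every orbit is periodic, with some period $q_k$, outside a
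small proportion of its time. Rigidity of this kind was found by Veech \cite{Ve2},
and it drives \cite{Ch} and \cite{KLR2}. A single scale saves only a constant factor.
Our main observation, Lemma \ref{lem:thin}, is that these savings multiply: the
iterated difference of $u_\lambda$ with steps $q_k$, $k\in S$, is supported on a
set of density at most $\delta^{2|S|}$. Proposition \ref{prop:crit} turns this into
a bound for the sum we want, in terms of the Fourier transform of the weights
against a product
\[
\prod_k\big(1+w_k(3\delta-\sin^2\pi q_k\theta)\big).
\]
This product does not depend on the starting point, which is why all orbits are
controlled at once. Products of a similar shape appear in Bourgain's treatment of
rank one systems \cite{Bo2}.

It remains to show that for each \emph{fixed} frequency $\theta\notin\Z$ the mean of
the product over $\lambda$ is exponentially small in the number of scales
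(Proposition \ref{prop:decay}). Any tower height can serve as the next period. So
it is enough that $\theta$ times the vector of heights often stays away from the
integer lattice. Estimates of this type underlie the work on weak mixing in
\cite{AF,AFS,BS}. Since our frequency is fixed before $\lambda$ is drawn, a short
argument with a drift function in the manner of \cite{EM} suffices. Rigid scales
become rare as $\delta\to0$, and the weights $w_k$ serve to make the gain at each of
them independent of $\delta$.

\section{A sufficient condition for a PNT}

We write $e(y)=e^{2\pi iy}$ and $\widehat b(\theta)=\int b(t)e(-t\theta)\,dt$.

\begin{proposition}\label{prop:crit}
Let $u:\R\to[0,1]$ be measurable, let $0<\delta\leq1$, and let $\cK$ be a finite
set. For $k\in\cK$ let $q_k>0$ and $w_k\in[0,1]$, and let $\ell\geq\sum_kq_k$. Put
\[
D_kv(t)=\tfrac12\big(v(t)-v(t+q_k)\big),\qquad D_S=\prod_{k\in S}D_k .
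\]
Assume that for every $S\subset\cK$ and every interval $Y$ of length $2\ell$,
\begin{equation}\label{eq:sparse}
|\{t\in Y:D_Su(t)\neq0\}|\leq\delta^{2|S|}|Y| .
\end{equation}
Then for every $b\in L^2(\R)$ supported in an interval of length $\ell$,
\[
\Big|\int b(t)u(t)\,dt\Big|^2\leq2\ell\int_\R|\widehat b(\theta)|^2
\prod_{k\in\cK}\big(1+w_k(3\delta-\sin^2\pi q_k\theta)\big)\,d\theta .
\]
\end{proposition}

\begin{proof}
Let $A_k=1-w_kD_k$ and $w_S=\prod_{k\in S}w_k$. All these operators commute.
Expanding $u=\prod_k(A_k+w_kD_k)u$, we get
\[
\int bu=\sum_{S\subset\cK}w_S\int b_S\,D_Su,\qquad b_S=\prod_{k\notin S}A_k^*b,
\]
where $A_k^*$ is obtained from $A_k$ by changing $q_k$ to $-q_k$. The function $b_S$
is supported in an interval of length $2\ell$, and $|D_Su|\leq1$. By
\eqref{eq:sparse} and two applications of Cauchy--Schwarz,
\[
\Big|\int bu\Big|^2\leq2\ell\Big(\sum_Sw_S\delta^{|S|}\|b_S\|_2\Big)^2
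\leq2\ell\prod_k(1+w_k\delta)\sum_Sw_S\delta^{|S|}\|b_S\|_2^2 .
\]
The Fourier multiplier of $A_k^*$ has squared modulus
\[
1-w_k(2-w_k)\sin^2\pi q_k\theta\leq1-w_k\sin^2\pi q_k\theta .
\]
By Plancherel's theorem the last sum over $S$ is therefore at most
\[
\int|\widehat b(\theta)|^2\prod_k\big(w_k\delta+1-w_k\sin^2\pi q_k\theta\big)\,d\theta .
\]
To finish, note that $(1+w\delta)(1+w\delta-wy)\leq1+w(3\delta-y)$ for
$w,y\in[0,1]$.
\end{proof}

\section{Quantitative results for Rauzy--Veech induction}

For $v\in\R^{\cA}$ we write $|v|$ for the maximum norm, and $\|v\|$ for the distance
from $v$ to $\Z^{\cA}$ in this norm. Fix $\sigma$ and $h\in\R_+^{\cA}$. Constants in
this section depend only on $d$ unless we indicate otherwise.

\subsection{Towers and balanced times}
We recall the standard facts that we use; see \cite{Ve1,Yo}.

\smallskip
(F1) In one step of the induction the last letters of the two orderings compete,
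and the one with the longer interval wins. The length of the loser is subtracted from
that of the winner, and the height of the winner is added to that of the loser.
The winner competes again in the next step. The new pair of orderings is irreducible.
After $n$ steps the lengths and heights satisfy
\[
\lambda=B_n^{T}\lambda^{(n)},\qquad h^{(n)}=B_nh,
\]
where $B_n\in SL(d,\Z)$ is non-negative. The $\lambda$ which begin with a given
finite path $\gamma$ of steps form the cone $B_\gamma^{T}\R_+^{\cA}$, where $B_\gamma$
is the matrix of the path.

(F2) At time $n$ the space $X$ is a disjoint union of $d$ towers for the flow, of
widths $\lambda^{(n)}_\beta$ and heights $h^{(n)}_\beta$. Tower $\beta$ is a stack
of rectangles $J\times[0,h_\alpha)$ with $J\subset I_\alpha$ and
$|J|=\lambda_\beta^{(n)}$. Suppose that $\gamma$ is the path from time $n$ to time
$n'$. Then a passage through tower $\beta$ of time $n'$ consists of passages through
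towers of time $n$, in an order that depends only on $\beta$, and
$B_\gamma(\beta,\alpha)$ of them go through tower $\alpha$.

(F3) For almost every $\lambda$ the induction never stops, every letter wins
infinitely often, and the rows of $B_n$ converge projectively to $\lambda$. The last
assertion is the unique ergodicity theorem of Masur and Veech \cite{Ma,Ve1}.

\smallskip
Let $\Prob$ be normalized Lebesgue measure on $\Delta_h$ and let $\E$ be the
expectation. By (F1), conditionally on the first $n$ steps, $\lambda^{(n)}$ is
uniformly distributed on $\Delta_{h^{(n)}}$. Equivalently, the vector of areas
$(\lambda^{(n)}_\alpha h^{(n)}_\alpha)_\alpha$ is uniform on the standard simplex.
Comparing volumes of simplices, the conditional probability of following $\gamma$
next is
\begin{equation}\label{eq:path}
\prod_\alpha\frac{h^{(n)}_\alpha}{(B_\gamma h^{(n)})_\alpha}.
\end{equation}
The same holds if $n$ is a stopping time. Hence the lemmas below may be applied
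conditionally, with the current data in place of $(\sigma,h)$.

The next lemma goes back to Kerckhoff \cite{Ke}; see also \cite{AGY}. We recall its
proof in the appendix.

\begin{lemma}\label{lem:ker}
There is $\Lambda=\Lambda(d)\geq2$ such that, for any $(\sigma,h)$, with probability
at least $1/\Lambda$ there is a time $n$ at which all coordinates of $h^{(n)}$ lie in
$[|h|,\Lambda|h|]$.
\end{lemma}

We call a positive vector $v$ \emph{balanced} if $|v|\leq\Lambda\min_\alpha v_\alpha$.
For $L\geq1$ let $\nu(L)$ be the first time $n\geq0$ at which $h^{(n)}$ is balanced
and $|h^{(n)}|\geq L|h|$.

\begin{lemma}\label{lem:tail}
There are $s\in(0,1/2]$ and $C>0$ such that
$\E\,|h^{(\nu(L))}|^{ds}\leq C(L|h|)^{ds}$ for all $\sigma$, $h$ and $L\geq1$.
\end{lemma}

\begin{proof}
Let $\zeta_j$ be the first time at which $|h^{(n)}|\geq(4\Lambda)^jL|h|$. A step at most
doubles the norm, so $|h^{(\zeta_j)}|\leq2(4\Lambda)^jL|h|$. By Lemma \ref{lem:ker},
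whatever happened up to time $\zeta_j$, there is a balanced time in
$[\zeta_j,\zeta_{j+1})$ with probability at least $1/\Lambda$. Hence
\[
\Prob\big(|h^{(\nu(L))}|\geq(4\Lambda)^jL|h|\big)\leq(1-1/\Lambda)^j,
\]
and any sufficiently small $s$ will do.
\end{proof}

\subsection{Divergence from the integer lattice}

\begin{lemma}\label{lem:drift}
There are $L\geq2$ and $C_0>0$ such that for all $\theta\in\R$ the following holds.
\begin{enumerate}
\item[(i)] For any $h$, we have
$\E\,\|\theta h^{(\nu(1))}\|^{-s}\ll_h\|\theta h\|^{-s}$.
\item[(ii)] If $h$ is balanced, then
$\E\,\|\theta h^{(\nu(L))}\|^{-s}\leq\frac12\|\theta h\|^{-s}+C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r=\|\theta h\|>0$. Let $\nu$ be the stopping time in question, and put
\[
B=B_\nu,\qquad\rho=|h^{(\nu)}|/|h|,\qquad r'=\|\theta h^{(\nu)}\| .
\]
Choose $x\equiv\theta h\pmod{\Z^{\cA}}$ with $|x|=r$, so that $r'=\|Bx\|$. The row sums
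of $B$ are at most $\rho|h|/\min_\alpha h_\alpha$. As $B\in SL(d,\Z)$, Cramer's rule gives
\begin{equation}\label{eq:crude}
r\ll\big(\rho|h|/\min\nolimits_\alpha h_\alpha\big)^{d-1}r' .
\end{equation}
Together with Lemma \ref{lem:tail} this proves (i).

Now let $h$ be balanced, so that the row sums of $B$ are at most $\Lambda\rho$. If
$\Lambda\rho r\geq1/2$, then \eqref{eq:crude} gives $r'\gg\rho^{-d}$. Otherwise
$|Bx|<1/2$, and so $r'=|Bx|$. Since $h^{(\nu)}$ is balanced,
\[
|\langle\lambda,x\rangle|=|\langle\lambda^{(\nu)},Bx\rangle|
\leq r'\sum_\beta\lambda^{(\nu)}_\beta\leq\frac{\Lambda r'}{\rho|h|}.
\]
In this case, therefore, $r'\geq Lr\xi/\Lambda$, where $\xi=|h|\,|\langle\lambda,x\rangle|/r$.

The variable $\xi$ is the absolute value of a linear form in the areas
$\lambda_\alpha h_\alpha$. Its coefficients are $x_\alpha|h|/(rh_\alpha)$, and after a
change of sign one of them is at least $1$. If all of them are at least $1/2$, then
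$\xi\geq1/2$. If not, two of them differ by at least $1/2$, and $\{\xi\leq y\}$ lies in
a slab of width $O(y)$ in the simplex. Either way $\Prob(\xi\leq y)\ll y$, and hence
$\E\,\xi^{-s}\ll1$. Adding the two cases and using Lemma \ref{lem:tail},
\[
\E\,(r')^{-s}\ll L^{-s}r^{-s}+\E\,\rho^{ds}\ll L^{-s}r^{-s}+L^{ds}.
\]
The implied constants do not depend on $L$, so (ii) follows on taking $L$ large.
\end{proof}

\subsection{Rigid stages}\label{sec:rigid}
We now fix the remaining constants, in the following order. Choose
$\delta\in(0,1/4]$ so small that
\begin{equation}\label{eq:delta}
\tfrac14r^{-s}+4r^2/\delta\geq3d+4C_0+1\qquad\text{for all }r>0,
\end{equation}
and put $\eps=\delta^2/(24\Lambda^2)$.

Let $\sigma'$ be an irreducible pair and $\alpha$ a letter. Apply (F3) to a typical
vector with $\lambda_\alpha>(1-\eps)\sum_\beta\lambda_\beta$. This gives a finite path
$\gamma=\gamma(\sigma',\alpha)$, starting at $\sigma'$, such that
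\begin{equation}\label{eq:rows}
B_\gamma(\beta,\alpha)\geq(1-\eps)\sum_{\alpha'}B_\gamma(\beta,\alpha')
\qquad\text{for every }\beta\in\cA .
\end{equation}
For a given $\sigma'$ the cones of these $d$ paths are disjoint, because $\eps<1/2$.
Let $M$ bound the row sums of the finitely many matrices $B_{\gamma(\sigma',\alpha)}$. Put
\[
p_0=(\Lambda M)^{-d},\qquad\omega=p_0\delta,
\]
and choose an integer $m_0\geq2$ with $2^{m_0}>\max(M,2\Lambda/\eps)$.

Let $\nu_0=\nu(1)$, and let $\nu_{j+1}$ be the first balanced time at which the norm
is at least $L|h^{(\nu_j)}|$. We refer to the time $n_k=\nu_{km_0}$ as \emph{stage}
$k$, and write
\[
h_k=h^{(n_k)},\qquad H_k=|h_k| .
\]
Let $\cF_k$ be the $\sigma$-algebra generated by the path up to time $n_k$. Each $h_k$
is balanced, $H_0\geq|h|$, and
\begin{equation}\label{eq:growth}
H_{k+1}\geq2^{m_0}H_k .
\end{equation}

Let $E_{k,\alpha}$ be the event that from time $n_k$ the induction follows
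$\gamma(\sigma',\alpha)$, where $\sigma'$ is the pair reached at that time. Along this
path the norm stays at most $MH_k<H_{k+1}$. So the path ends before time $n_{k+1}$, and
$E_{k,\alpha}\in\cF_{k+1}$. By \eqref{eq:path} we have
$\Prob(E_{k,\alpha}\mid\cF_k)\geq p_0$. On $E_{k,\alpha}$ we say that stage $k$ is
\emph{rigid}, with letter $\alpha$, and we put
\[
q_k=(h_k)_\alpha,\qquad w_k=\frac{p_0}{\Prob(E_{k,\alpha}\mid\cF_k)}\leq1,\qquad
\Phi_k(\theta)=1+w_k(3\delta-\sin^2\pi q_k\theta).
\]
If stage $k$ is not rigid we put $\Phi_k=1$. In all cases $0\leq\Phi_k\leq2$.

\begin{proposition}\label{prop:decay}
For all $\theta\in\R$ and all integers $0\leq k<K$,
\[
\E\prod_{k\leq j<K}\Phi_j(\theta)\ll_h(1-\omega)^{K-k}\|\theta h\|^{-s}.
\]
\end{proposition}

\begin{proof}
We may assume that $\|\theta h\|>0$. Put $r_j=\|\theta h_j\|$, $V_j=r_j^{-s}$ and
$G_j=1+\omega V_j$. Applying Lemma \ref{lem:drift}(ii) $m_0$ times, we get
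\begin{equation}\label{eq:V}
\E(V_{j+1}\mid\cF_j)\leq\tfrac14V_j+2C_0 .
\end{equation}
By the choice of $w_j$, every letter contributes with the same weight $p_0$ to the
mean of $\Phi_j$. Since $|\sin\pi y|\geq2\operatorname{dist}(y,\Z)$,
\[
\E(\Phi_j\mid\cF_j)=1+p_0\sum_\alpha\big(3\delta-\sin^2\pi(h_j)_\alpha\theta\big)
\leq1+\omega\big(3d-4r_j^2/\delta\big).
\]
Using $\Phi_j\leq2$, then \eqref{eq:delta}, and finally $\omega\leq1/4$, we obtain
\begin{align*}
\E(\Phi_jG_{j+1}\mid\cF_j)
&\leq1+\omega\big(3d-4r_j^2/\delta\big)+2\omega\big(\tfrac14V_j+2C_0\big)\\
&\leq1-\omega+\tfrac34\omega V_j\leq(1-\omega)G_j .
\end{align*}
The $\Phi_j$ are non-negative and $\cF_{j+1}$-measurable, and $G_K\geq1$. By iteration
the expectation in the statement is at most $(1-\omega)^{K-k}\E\,G_k$. Finally,
\eqref{eq:V} and Lemma \ref{lem:drift}(i) give
$\E\,G_k\ll\E\,V_0+1\ll_h\|\theta h\|^{-s}$.
\end{proof}

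\begin{lemma}\label{lem:as}
Let $\varrho(k)$ be the number of rigid stages in $[k,2k)$. There is $C_1\geq1$ such
that almost surely, for all large $k$,
\[
H_k\leq e^{C_1k}\qquad\text{and}\qquad2^{-\varrho(k)}\leq(1-p_0/4)^k .
\]
\end{lemma}

\begin{proof}
Iterating Lemma \ref{lem:tail} gives $\E\,H_k^{ds}\ll_hC^k$ for some $C=C(d)$. Each stage
is rigid with conditional probability at least $p_0$, so
$\E\,2^{-\varrho(k)}\leq(1-p_0/2)^k$. Both claims follow from Markov's inequality and
the Borel--Cantelli lemma.
\end{proof}

\section{Orbits at rigid stages}

The following proposition is the common part of the two theorems.

\begin{proposition}\label{prop:key}
There are $0<c'\leq c<1$, depending only on $d$, and for each large integer $N$ a
random function $\Psi_N(\theta)\geq0$, with the following properties.
\begin{enumerate}
\item[(i)] $\E\,\Psi_N(\theta)\ll_hN^{-6c}\|\theta h\|^{-s}$ for all $\theta\in\R$.
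\item[(ii)] For almost every $\lambda$ and all $N\geq N_0(\lambda)$, the inequality
\[
\int b(t)1_R(\phi_tz)\,dt\geq\big(\mu(R)-N^{-c'}\big)\int b(t)\,dt
-O\big((N\cE_N(b))^{1/2}\big)
\]
holds for every $z\in X$, every rectangle $R$ and every non-negative $b\in L^2(\R)$
supported in $[0,3N]$. Here the implied constant is absolute and
\[
\cE_N(b)=\int_\R|\widehat b(\theta)|^2\min(1,N^c|\theta|)^2\,\Psi_N(\theta)\,d\theta .
\]
\end{enumerate}
\end{proposition}

We say that a measurable $f:X\to[0,1]$ has \emph{level} $k$ if on each tower of stage
$k$ it depends only on the height in the tower. By (F2) it then has level $j$ for all
$j\geq k$. Proposition \ref{prop:key} rests on two deterministic lemmas. In both of them
$f$ has level $k$, the point $z\in X$ is arbitrary, and $u(t)=f(\phi_tz)$ for $t\in\R$.

\begin{lemma}\label{lem:thin}
Let $S\subset[k,K)$ be a set of rigid stages. Then for every interval $Y$ of length at
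least $H_K/\Lambda$,
\[
|\{t\in Y:D_Su(t)\neq0\}|\leq\delta^{2|S|}|Y| .
\]
\end{lemma}

\begin{lemma}\label{lem:low}
For all $t\in\R$ and $H>0$,
\[
\Big|\frac1H\int_t^{t+H}u(y)\,dy-\int f\,d\mu\Big|\leq2^{-\varrho(k)}+\frac{2H_{2k}}H .
\]
\end{lemma}

We deduce the proposition from the lemmas, and prove them afterwards.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put
\[
c=\frac{\omega}{12C_1},\qquad K=\Big\lfloor\frac{\log N}{C_1}\Big\rfloor,\qquad
k=\Big\lfloor\frac{cK}3\Big\rfloor,\qquad\Psi_N=\prod_{k\leq j<K}\Phi_j .
\]
Since $K-k\geq K/2$ and $(1-\omega)^{K/2}\ll N^{-6c}$, part (i) follows from
Proposition \ref{prop:decay}.

For (ii), take $\lambda$ as in Lemma \ref{lem:as} and $N$ large. Then $H_K\leq N$ and
$H_{2k}\leq N^{2c/3}$. Write $R=J\times J'$. The bases of the rectangles which make up
the towers of stage $k$ partition the interval, and each has length at most
$\Lambda/H_k$. Let $J^-$ be the union of those contained in $J$, and let $f$ be the
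indicator function of $J^-\times J'$. Then $f$ has level $k$, it satisfies $f\leq1_R$,
and by \eqref{eq:growth}
\[
\int f\,d\mu\geq\mu(R)-2\Lambda|h|/H_k\geq\mu(R)-2\Lambda2^{-k}.
\]
As $b\geq0$, it suffices to bound $\int bu$ from below.

Let $\psi=N^{-c}1_{[0,N^c]}$ and split $b=b*\psi+b^\sharp$. By Lemmas \ref{lem:low} and
\ref{lem:as},
\begin{align*}
\int(b*\psi)u&=\int b(t)\,N^{-c}\int_t^{t+N^c}u(y)\,dy\,dt\\
&\geq\Big(\mu(R)-2\Lambda2^{-k}-(1-p_0/4)^k-2N^{-c/3}\Big)\int b .
\end{align*}
Since $k\asymp\log N$, the three error terms add up to at most $N^{-c'}$ for some
$c'=c'(d)\in(0,c]$.

The function $b^\sharp$ is supported in $[0,4N]$, and
\[
|\widehat{b^\sharp}(\theta)|=|\widehat b(\theta)|\,|1-\widehat\psi(\theta)|
\ll|\widehat b(\theta)|\min(1,N^c|\theta|).
\]
We apply Proposition \ref{prop:crit} to $b^\sharp$, with $\ell=4N$ and with $\cK$ the
set of rigid stages in $[k,K)$. We have $\sum_{j\in\cK}q_j\leq H_K\leq\ell$ by
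\eqref{eq:growth}, and \eqref{eq:sparse} holds by Lemma \ref{lem:thin}. This gives
$|\int b^\sharp u|^2\ll N\cE_N(b)$, which completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:thin}}
The passages of the orbit of $z$ through the towers of stage $j$ cut $\R$ into
half-open intervals, which we call \emph{$j$-blocks}. The \emph{type} of a block is
the letter of its tower. All $j$-blocks have length between $H_j/\Lambda$ and $H_j$.
If $j\geq k$, the restrictions of $u$ to two $j$-blocks of the same type are translates
of each other.

Suppose that stage $j$ is rigid with letter $\alpha$, and consider a $(j+1)$-block made
of $m$ $j$-blocks. The rows of the matrix of the path from $n_j$ to $n_{j+1}$ are
non-negative combinations of the rows in \eqref{eq:rows}. Hence
\begin{equation}\label{eq:few}
\text{at most $\eps m$ of these $j$-blocks have a type other than $\alpha$.}
\end{equation}
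Call a $j$-block \emph{regular} if it and the next two $j$-blocks have type $\alpha$.
We have $m\geq H_{j+1}/(\Lambda H_j)\geq2/\eps$. So at most $3\eps m+2\leq4\eps m$ of our
$m$ blocks are irregular. They fill at most a proportion $4\Lambda\eps$ of the
$(j+1)$-block.

Say that $Z\subset\R$ is \emph{$(j,y)$-thin} if $|Z\cap Y|\leq y|Y|$ for every interval
$Y$ of length at least $H_j/\Lambda$. This property persists when $j$ is increased.
We introduce the elements of $S$ in increasing order. Let $j\in S$, let
$v=D_{S\cap[k,j)}u$, and suppose that $Z=\{v\neq0\}$ is $(j,y)$-thin. For the least
element of $S$ this holds with $y=1$. It is enough to show that $\{D_jv\neq0\}$ is
$(j+1,\delta^2y)$-thin.

By \eqref{eq:growth}, the periods $q_i$ with $i\in S$, $i<j$ add up to at most
$H_j/\Lambda\leq q_j$. So $v(t)$ is a fixed linear combination of values $u(t+t')$ with
$0\leq t'\leq q_j$. If $t$ lies in a regular $j$-block, then each such $t+t'$ lies in a
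block of type $\alpha$ which is followed by another block of type $\alpha$. These blocks
have length $q_j$, so $u(t+t')=u(t+t'+q_j)$. Hence $D_jv$ vanishes on all regular blocks.

In an irregular block, the set $\{D_jv\neq0\}$ is contained in $Z\cup(Z-q_j)$, and so
it has density at most $2y$. Its density in each $(j+1)$-block is therefore at most
$8\Lambda\eps y$. An interval $Y$ of length at least $H_{j+1}/\Lambda$ is covered by
$(j+1)$-blocks of total length at most $|Y|+2H_{j+1}\leq3\Lambda|Y|$. The density in $Y$
is thus at most $24\Lambda^2\eps y=\delta^2y$, as required. \qed

\subsection{Proof of Lemma \ref{lem:low}}
For $j\geq k$, the mean of $u$ over a $j$-block equals the mean of $f$ over the
corresponding tower. Let $U_j$ be the smallest interval containing these $d$ means.
Then $\int f\,d\mu\in U_j$ and $|U_k|\leq1$. Each mean at stage $j+1$ is a convex
combination of the means at stage $j$, so $U_{j+1}\subset U_j$. If stage $j$ is rigid
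with letter $\alpha$, then by \eqref{eq:few} each of these combinations gives weight at
least $1-\Lambda\eps\geq1/2$ to $\alpha$, so that $|U_{j+1}|\leq|U_j|/2$. Therefore
$|U_{2k}|\leq2^{-\varrho(k)}$. The interval $[t,t+H]$ consists of complete
$2k$-blocks and of at most two pieces, each of length at most $H_{2k}$. The lemma
follows. \qed

\section{PNT for interval exchanges -- proof of Theorem \ref{th:iet}}\label{sec:iet}

Fix an integer $m\geq1/c$ and put $\kappa=\min(c',1/m)$. By linearity we may assume that
$0\leq a_n\leq1$. Let
\[
A_N(\theta)=\sum_{n\leq N}a_ne(-n\theta),\qquad\text{so that}\qquad
\int_0^1|A_N(\theta)|^2\,d\theta\leq N .
\]
Nothing else about the sequence will be used.

Take $h=\one=(1,\dots,1)$ and $b_N=\sum_{n\leq N}a_n1_{[n,n+1)}$. For an interval
$J\subset I_\alpha$ and $R=J\times[0,1)$,
\[
\int b_N(t)1_R(\phi_t(x,0))\,dt=\sum_{n\leq N}a_n1_J(T^nx).
\]
We have $|\widehat{b_N}(\theta)|^2=|A_N(\theta)|^2\sin^2(\pi\theta)/(\pi\theta)^2$.
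Considering $|\theta|\leq1/2$ and $|\theta|>1/2$ separately, we see that
\[
\frac{\sin^2\pi\theta}{(\pi\theta)^2}\,\min(1,N^c|\theta|)^2\,\|\theta\one\|^{-s}
\ll\frac{N^c}{1+\theta^2}.
\]
Since $A_N$ has period one, Proposition \ref{prop:key}(i) gives
$\E\,\cE_N(b_N)\ll N^{1-5c}$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\cE_N(b_N)\leq N^{1-2c}
\end{equation}
outside a set of probability $O(N^{-2c})$. These probabilities are summable over
$N=j^m$, $j\geq1$. So almost surely \eqref{eq:markov} holds for all large $N$ of this
form. For such $N$, Proposition \ref{prop:key}(ii) gives
\begin{equation}\label{eq:lower}
\sum_{n\leq N}a_n1_J(T^nx)\geq|J|\sum_{n\leq N}a_n-O(N^{1-\kappa}),
\end{equation}
uniformly in $x$ and in $J\subset I_\alpha$.

Any interval is a union of at most $d$ intervals of this kind, so \eqref{eq:lower}
holds for all $J$. Applying it to the two components of $[0,1)\setminus J$ gives the
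matching upper bound. Consecutive $m$-th powers of size $N$ differ by $O(N^{1-1/m})$, so
\eqref{eq:main} holds for all $N$.

Now let $(a_n)$ be the indicator function of the primes. Since $\pi(N)\gg N/\log N$, the
points $T^px$, $p\leq N$, have discrepancy $O(N^{-\kappa}\log N)$, uniformly in $x$. This
gives the limit for continuous $f$, and Koksma's inequality
\cite[Chapter 2, Theorem 5.1]{KN} gives the error term for $f$ of bounded variation. \qed

\begin{proof}[Proof of Corollary \ref{cor:join}]
Let $F\subset[0,1)$ be the finite set made of $0$, the discontinuities of $S$, and the
endpoints of $J'$ other than $1$. Given $y$ and $N$, let $\rho$ be the least non-negative
difference $S^ny-y_0$ with $0\leq n\leq N$ and $y_0\in F$. Suppose that it is attained at
$n=n_0$ and $y_0$. For $0\leq n\leq N$ no point of $F$ lies in $(S^ny-\rho,S^ny]$. By
induction $S^n(y-\rho)=S^ny-\rho$, and hence $1_{J'}(S^ny)=1_{J'}(S^{n-n_0}y_0)$.

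Split the sum at $n=n_0$. Up to one term, the two parts are sums as in \eqref{eq:main},
for $T$ and for $T^{-1}$, with starting point $T^{n_0}x$ and with weights
$1_{J'}(S^ny_0)$ and $1_{J'}(S^{-n}y_0)$. There are finitely many such sequences of weights,
and $T^{-1}$ is an IET with the same lengths and with the two orderings interchanged.
So Theorem \ref{th:iet} applies.
\end{proof}

\section{PNT for translation flows -- proof of Theorem \ref{th:flow}}

Again we assume that $0\leq a_n\leq1$. The time-$\tau$ map for the data $(\lambda,h)$ is
conjugate, by a diagonal linear map, to the time-$(\tau/y)$ map for $(y\lambda,h/y)$.
As $h$ is arbitrary, it is enough to treat $\tau\in[1,2]$. Put $\eta=N^{-c}$ and
\[
b_{N,\tau}=\eta^{-1}\sum_{n\leq N}a_n1_{[\tau n,\tau n+\eta]} .
\]
For a rectangle $R=J\times J'$ let $R^-=J\times(J'\cap(J'+\eta))$. Then
$\mu(R^-)\geq\mu(R)-O_h(\eta)$. If $\phi_tz\in R^-$ for some $0\leq t\leq\eta$, then
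$z\in R$. Therefore
\begin{equation}\label{eq:smooth}
\sum_{n\leq N}a_n1_R(\phi_{\tau n}z)\geq\int b_{N,\tau}(t)1_{R^-}(\phi_tz)\,dt .
\end{equation}

We have $|\widehat{b_{N,\tau}}(\theta)|\leq|A_N(\tau\theta)|\min(1,|\eta\theta|^{-1})$, and by
periodicity
\[
\min(1,N^c|\theta|)^2\int_1^2|A_N(\tau\theta)|^2\,d\tau
\leq\min(1,N^c|\theta|)^2\Big(1+\frac1{|\theta|}\Big)N\leq2N^{1+c}.
\]
For any letter $\alpha$, the function $\|\theta h\|^{-s}$ is bounded by
$\operatorname{dist}(\theta h_\alpha,\Z)^{-s}$, which is periodic and locally integrable.
So Proposition \ref{prop:key}(i) gives
\[
\int_1^2\E\,\cE_N(b_{N,\tau})\,d\tau
\ll_hN^{1-5c}\int_\R\min(1,|\eta\theta|^{-2})\,\|\theta h\|^{-s}\,d\theta\ll_hN^{1-4c}.
\]
Hence $\cE_N(b_{N,\tau})\leq N^{1-2c}$ outside a set of pairs $(\lambda,\tau)$ of measure
$O_h(N^{-2c})$. As in Section \ref{sec:iet}, for almost every pair this holds for all
large $N=j^m$. Then \eqref{eq:smooth} and Proposition \ref{prop:key}(ii) give
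\[
\sum_{n\leq N}a_n1_R(\phi_{\tau n}z)\geq\mu(R)\sum_{n\leq N}a_n-O(N^{1-\kappa}),
\]
uniformly in $z$ and $R$. The complement of a rectangle is a disjoint union of at most
$d+3$ rectangles, which gives the upper bound. We pass to all $N$ as before. This proves
the first assertion.

For the second we use Veech's zippered rectangles \cite{Ve1,Yo}. Up to a null set, the
surfaces of area one in a stratum are covered by countably many charts in which the
vertical flow is the special flow with data $(\sigma,\lambda,h)$. Here $h$ lies in an open
cone $H_\sigma^+$ of a linear subspace of $\R^{\cA}$, and $\lambda\in\Delta_h$. In these
charts the Masur--Veech measure projects to a measure which is absolutely continuous with
respect to Lebesgue measure on the pairs $(h,\lambda)$. The time-$\tau$ map for
$(\lambda,h)$ is conjugate to the time-one map for $(\tau\lambda,h/\tau)$. By the first
assertion and Fubini's theorem in polar coordinates on $H_\sigma^+$, the estimate holds
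with $\tau=1$ for almost every $(h,\lambda)$.

Finally, take $(a_n)$ to be the indicator function of the primes, and note that a continuous
function on the surface is a uniform limit of linear combinations of indicator
functions of rectangles. \qed

\section{Appendix: returns to balanced heights}

We prove Lemma \ref{lem:ker}, following the argument of \cite{Ke,AGY}. Call a letter
\emph{large} at time $n$ if its height is at least $|h|$. Heights never decrease, so a large
letter stays large. We show by induction on $j\leq d$ that there is $\Lambda_j=\Lambda_j(d)$
such that, with probability at least $1/\Lambda_j$, the induction reaches a time with at least
$j$ large letters and with norm at most $\Lambda_j|h|$. The case $j=1$ is trivial, and the case
$j=d$ is the lemma.

Suppose that such a time has been reached for some $j<d$, and let $\cB$ be the set of large
letters. We may assume that $|\cB|=j$. Take a shortest path, possibly empty, to a pair in which
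one of the two competing letters lies outside $\cB$. It exists by (F3). Its length is bounded
in terms of $d$, since there are finitely many pairs and finitely many sets $\cB$. Only letters
of $\cB$ compete along it, and their heights are comparable. By \eqref{eq:path} it is followed
with probability $\gg1$. At its end the norm is $O(|h|)$, and $\cB$ is still the set of large
letters.

At this moment the vector of areas is uniform on the simplex. So with conditional probability
at least $1/2$ all areas are at least $1/(2d^2)$. Assume this, and continue until a new letter
becomes large. This happens no later than the first win of a letter of $\cB$, which occurs by
(F3). Indeed, the loser of that step lies outside $\cB$: it is either the original competitor
from outside $\cB$ or the winner of the preceding step. It then receives the height of a large
letter.

Before the final step no letter of $\cB$ has won, so the lengths of these letters have not
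changed. Areas are at most $1$, so their heights have grown by a factor of at most $2d^2$.
The other heights are less than $|h|$. The final step at most doubles the norm. We have
therefore reached, with probability $\gg1$, a time with $j+1$ large letters and norm $O(|h|)$.
This completes the induction. \qed

\end{document}
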